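\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb,geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\def\NN{\mathcal N}
\def\CC{\mathcal C}
\def\IR{\mathbb R}
\def\IS{\mathbb S}
\def\eps{\epsilon}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Question}[Theorem]{Question}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\title{Type II Singularities in Dimension Four and Steady Solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider finite-time singularities of the Ricci flow on closed four-manifolds, with no assumption on curvature or symmetry. We show that a singularity is of Type II if and only if some sequence of rescalings converges smoothly to a complete nonflat steady gradient Ricci soliton. This extends to dimension four a theorem of Hamilton in dimension three. As a consequence, every finite-time singularity in dimension four has a smooth nonflat soliton among its singularity models.
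\end{abstract}

\tableofcontents

\section{Introduction}

Steady solitons are studied mainly because they are expected to model Type II singularities of the Ricci flow. In dimension four they are by now well understood in several respects. Their tangent flows at infinity were found in \cite{BCDMZ21}. Under $\sec\ge0$ and noncollapsing, their dimension reductions were found by Chan, Ma and Zhang \cite{CMZ23}, and they have since been classified by Deng \cite{Den26}; see also Fang \cite{Fan26}. This paper concerns the expectation itself.

Let $(M^n,g_t)_{t\in[0,T)}$ be a Ricci flow on a closed manifold which becomes singular at $T<\infty$. It is of \textbf{Type II} if
\[
\sup_{M\times[0,T)}(T-t)|{\Rm}|=\infty,
\]
and of \textbf{Type I} otherwise. A \textbf{singularity model} is a complete nonflat pointed limit, in the smooth Cheeger-Gromov-Hamilton sense, of flows $\lambda_i^{-2}g_{t_i+\lambda_i^2t}$ with $t_i\to T$ and $\lambda_i\to0$. A \textbf{steady soliton} is a complete manifold with $\Ric=\nabla^2f$ for some function $f$. A Type I flow has a shrinking soliton as a singularity model \cite{Nab10,EMT11}. The complementary question comes from Hamilton's work \cite{Ha93,Ha95}.

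\begin{Question}\label{q}
Does every Type II flow have a steady soliton as a singularity model?
\end{Question}

The answer is yes in dimension three, and when $\Rm\ge0$. The proof uses the equality case of Hamilton's Harnack inequality, so it depends on the sign of the curvature. In dimension four the answer is also yes for the symmetric examples of \cite{AIK15,App19}, where one finds the Bryant soliton and the Eguchi-Hanson metric. For general flows, Bamler's theory \cite{Bam20c} produces shrinking solitons and Ricci-flat cones, which may be singular. We answer Question \ref{q} in dimension four.

\begin{Theorem}\label{thm: main}
Let $(M^4,g_t)_{t\in[0,T)}$ be a Ricci flow on a closed four-manifold which becomes singular at $T<\infty$. It is of Type II if and only if one of its singularity models is a steady soliton.

If it is of Type II and $M$ is orientable, then the model can be chosen to be one of the following:
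\begin{enumerate}[(a)]
\item a nonflat Ricci-flat ALE manifold;
\item a steady soliton with bounded curvature and $R>0$, whose tangent flow at infinity is $(\IS^3/\Gamma)\times\IR$ or $\IS^2\times\IR^2$.
\end{enumerate}
\end{Theorem}

Together with \cite{EMT11}, this gives the following.

\begin{Corollary}
Every finite-time singularity of the Ricci flow on a closed four-manifold has a smooth, complete, nonflat gradient Ricci soliton, shrinking or steady, as a singularity model.
\end{Corollary}

If the tangent flow in (b) is $\IS^3\times\IR$, then the soliton is asymptotically cylindrical by \cite{BCDMZ21,CMZ23}, and so it is the Bryant soliton by a theorem of Chan and Lai \cite{CL26}. We do not claim that the blow-up at the points of maximal curvature is steady.

\medskip
\noindent\textbf{Remark.} \emph{The closest earlier work is that of Bamler and Lai \cite{BL26}. They show that an ancient asymptotically cylindrical flow with dominant linear mode is exponentially asymptotic to a Bryant soliton times a Euclidean factor. They identify the flow itself when it is a $\kappa$-solution. The estimates of Section \ref{sec: potential} are close in content to their asymptotics, and Appendix \ref{app} uses their results. Ancient flows asymptotic to $\IR^4/\Gamma$ were treated by Lopez and Ozuch \cite{LO24} under spin and decay assumptions.}
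\medskip

The idea of the proof is as follows. A Type II flow contains a region close to a flat cone or a cylinder, which surrounds a core of unknown geometry. We never examine the core. If $u$ solves the heat equation, then
\[
P=R-2\Delta u-|\nabla u|^2+1\qquad\text{satisfies}\qquad(\partial_t-\Delta)P=2|{\Ric}-\nabla^2u|^2 .
\]
So a core which stays away from the steady solitons emits a definite flux of $P$. In the surrounding region, on the other hand, this flux is to leading order the time derivative of a bounded quantity, and its long-time average must vanish. We carry this out for cones, with $u$ constant, in Section \ref{sec: cone}. For cylinders the flux is exponentially small, and the argument occupies Sections \ref{sec: cyl}--\ref{sec: flux}.

\section{Preliminaries}

We fix the flow $(M^4,g_t)_{t\in[0,T)}$ and pass to subsequences without comment. We write $a_i\ll b_i$ if $a_i/b_i\to0$, and $\Box=\partial_t-\Delta$. For $z=(x,t)$, let $\nu_{z;s}$ be the conjugate heat kernel measure and $\NN_z(\tau)$ the pointed Nash entropy. For $z'=(x',t')$ put
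\[
d^*(z,z')=\inf\big\{a>0:\ |t-t'|\le a^2,\ d_{W_1}(\nu_{z;t-a^2},\nu_{z';t-a^2})\le a\big\}.
\]
A \emph{blow-up sequence} is a sequence $\lambda_i^{-2}g_{t_i+\lambda_i^2t}$ with $t_i\to T$ and $\lambda_i\to0$. It satisfies $R\ge-o(1)$.

\begin{Theorem}[Bamler \cite{Bam20a,Bam20b,Bam20c}]\label{thm: Bam}\
\begin{enumerate}[(a)]
\item $\NN_z$ is nonincreasing and uniformly bounded below, and $\NN_z(0)=0$. There is $\eps_0>0$ such that $\NN_z(a^2)\ge-\eps_0$ implies $|{\Rm}|(z)\le(\eps_0a)^{-2}$.
\item The measure $\nu_{z;t-\tau}$ has variance at most $C\tau$ and density at most $C\tau^{-2}$, and $\int R\,d\nu_{z;t-\tau}\le2/\tau$. The $W_1$-distance between two conjugate heat flows is nondecreasing in time.
\item $d^*$ satisfies the triangle inequality and is symmetric up to a constant factor. It is at most $Ca$ on a parabolic ball of radius $a$ where $|{\Rm}|\le a^{-2}$.
\item A blow-up sequence based at points $z_i$ has an $\mathbb F$-limit, which we call a \emph{limit flow}. The convergence is smooth on the regular part, and the Nash entropies converge. Rescaled limits of limit flows, in particular their tangent flows, are limit flows.
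\item If the Nash entropy of the base point is constant, then the limit flow is a shrinking soliton on an orbifold with isolated singularities. We call it a \emph{limit soliton}. Either $R>0$ on it, or it is a flat cone $\IR^4/\Gamma$. If $\Ric\equiv0$ on the regular part of a limit flow, then it is a static orbifold with isolated singularities.
\end{enumerate}
\end{Theorem}

A \emph{center} of $z$ at time $t-\tau$ is a point within $W_1$-distance $C\sqrt\tau$ of $\nu_{z;t-\tau}$. By a \emph{cylinder} we mean one of the shrinking solitons
\[
(\IS^3/\Gamma)\times\IR,\qquad \IS^2\times\IR^2,\qquad(\IS^2\times_{\mathbb Z_2}\IR)\times\IR .
\]
By the classification of three-dimensional shrinkers \cite{CCZ08}, these are all the smooth orientable nonflat shrinkers which split off a line. Only finitely many of them obey a given lower entropy bound.

\begin{Theorem}[\cite{LW21,CM25}; for quotients, {\cite[Theorem 5.5]{LZ23}}, \cite{FL26}]\label{thm: isolated}
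A smooth shrinker which is sufficiently close to a given cylinder in the pointed Gromov-Hausdorff sense, both being based at minimum points of their potentials, is isometric to it.
\end{Theorem}

The next lemma is a variant of the computations behind the Harnack inequalities of \cite{Per02,CH09}. We write tensor equations in Uhlenbeck's frames. Then $\Ric$, and the Hessian of any solution of the heat equation, solve the \emph{Lichnerowicz equation} $\Box h_{ij}=2R_{ikjl}h_{kl}$.

\begin{Lemma}\label{lem: P}
Let $\Box u=0$, and put
\[
h=\Ric-\nabla^2u,\qquad w=1-|\nabla u|^2-\Delta u,\qquad P=\tr h+w .
\]
Then
\begin{equation}\label{eq: P}
\Box w=-2\langle h,\nabla^2u\rangle,\qquad \Box P=2|h|^2,\qquad \nabla P=2\big(\dv h+h(\nabla u)\big).
\end{equation}
If $u$ is defined on $M\times[s-\tau,t]$ with $|\nabla u|\le1$, then for $z=(x,t)$ and $s\le t$,
\begin{equation}\label{eq: P lower}
P(z)\ge2\int_s^t\!\!\int|h|^2\,d\nu_{z;t'}\,dt'+\inf R-4\tau^{-1/2}.
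\end{equation}
\end{Lemma}

\begin{proof}
The identities follow from $\Box R=2|{\Ric}|^2$, $\Box\Delta u=2\langle\Ric,\nabla^2u\rangle$, $\Box|\nabla u|^2=-2|\nabla^2u|^2$, and the Bianchi identity. The third of these formulas gives a time $s'\in[s-\tau,s]$ with $\int|\nabla^2u|^2d\nu_{z;s'}\le1/(2\tau)$. Since $P\ge R-2\Delta u$, we have $\int P\,d\nu_{z;s'}\ge\inf R-4\tau^{-1/2}$. Now integrate $\Box P=2|h|^2$.
\end{proof}

\section{Flat Cones}\label{sec: cone}

In this section we prove the following.

\begin{Theorem}\label{thm: cone}
If $\IR^4/\Gamma$ is a limit soliton for some $\Gamma\ne1$, then some singularity model is a Ricci-flat ALE manifold.
\end{Theorem}

Choose such a group $\Gamma$ of the least possible order.

\begin{Proposition}\label{prop: bubble}
There is a limit flow with $\Ric\equiv0$, $\Rm\not\equiv0$ and $\NN\ge-\log|\Gamma|$.
\end{Proposition}

\begin{proof}[Proof of Theorem \ref{thm: cone}]
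This limit flow is a static orbifold. At an orbifold point with group $\Gamma'$ the tangent flow is $\IR^4/\Gamma'$, so $|\Gamma'|\ge|\Gamma|$. Then the Nash entropy at this point is constant, and the orbifold is a flat cone, which is false. So the limit is smooth. It has Euclidean volume growth, and hence it is ALE \cite{CN15}.
\end{proof}

For the rest of this section we suppose that Proposition \ref{prop: bubble} is false.

\subsection{The conical region}

Take a blow-up sequence converging to the soliton $\IR^4/\Gamma$. Let $K$ be the density of $\nu$, and put $f=-\log K$. Since the entropy converges to a constant, $\Ric+\nabla^2f-g/(2|t|)\to0$ in $L^2(d\nu\,dt)$ on compact time intervals. Since $\frac d{dt}\int R\,d\nu=2\int|{\Ric}|^2d\nu$ and $\int R\,d\nu\le2/|t|$, the functions $R$ are bounded in $L^2$. They tend to zero on the regular part, and so in $L^1$. The same identity now gives $\Ric\to0$ in $L^2$.

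Rescale further, sufficiently slowly, about the vertex at time $-1$, and multiply $K$ by a constant. The new flows converge to the static cone for all $t\in\IR$. For $|t|\le4$ we have $K\le C$ everywhere, $K\to1$ smoothly away from the vertex, and
\begin{equation}\label{eq: small}
\int_{-4}^4\!\int_M\big(|{\Ric}|^2+|\nabla^2f-o(1)g|^2\big)K\,dg\,dt\to0 .
\end{equation}
We omit the index $i$.

Fix a small $\delta>0$. Call $z=(x,t)$ \emph{$\delta$-conical} if, for some $d>0$, the flow rescaled by $d^{-2}$ is $\delta$-close in $C^{[1/\delta]}$, on the time interval of radius $1/\delta$ about $t$, to the static annulus $\{\delta<|x|<1/\delta\}\subset\IR^4/\Gamma$, with $z$ on $\{|x|=1\}$. Let $e(z)$ be the supremum of $d^2|{\Rm}|$ over the part of this region where $10^{-2}\le|x|\le10^2$ and the rescaled time is within $10^4$ of $t$.

\begin{Lemma}\label{lem: radial}
There is a smooth function $s\approx d^2$ near the $\delta$-conical points with the following property. Each such point $z$ has an annular parabolic neighborhood of size comparable to $d$, with coordinates in $\IR^4/\Gamma$, in which $g-g_{\rm Euc}$ and $s-|x|^2$ are $O(e(z))$ in the scale-invariant $C^6$ norm.
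\end{Lemma}

\begin{proof}
Let $d=1$. By interior estimates, the derivatives of $\Rm$ are $O(e)$. The universal cover of an annulus of fixed size therefore carries coordinates in which $g_t-g_{\rm Euc}=O(e)$. In these coordinates the deck transformations are within $O(e)$ of Euclidean motions. An approximate representation of a finite group is close to a true one, with a comparable error, and nearby representations are conjugate. So, after averaging, the coordinates are $\Gamma$-equivariant. The estimate persists at nearby times because $\partial_tg=O(e)$.

The origin is the only point fixed by $\Gamma$. Hence the functions $|x|^2$ of two overlapping charts differ by $O(e)$. We patch them by a partition of unity.
\end{proof}

For $|t|\le3$, follow the level sets of $s(\cdot,t)$ inward from $s=2$. Let $s_*(t)$ be the infimum of those $\sigma$ for which the annulus $\{\sigma\le s\le2\}$ consists of $\delta$-conical points with $K>1/2$. Since the flows are smooth, $s_*>0$. Moreover $s_*\to0$ uniformly along the sequence. Define
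\[
s_0(t)=\max\Big\{|t|-1,\ \sup_{t'}\big(2s_*(t')-|t-t'|\big)\Big\},\qquad D=\{(s,t):s_0(t)\le s\le1\}.
\]
The function $s_0$ is $1$-Lipschitz. If $(s,t)\in D$, then the box $|s'-s|,|t'-t|\le s/4$ lies above the graph of $s_*$. Since $K\le C$, interior estimates give
\begin{equation}\label{eq: K der}
s^{1/2}|\nabla K|+s|\nabla^2K|+s|\partial_tK|\le C
\end{equation}
near all conical points.

A bar denotes the average over a level set of $(s,t)$. We regard $e$ as a function of $(s,t)$ by taking its supremum over the level set, and we put
\[
a=\sup\sum_{l\le2}s^{1+l/2}|\nabla^l{\Ric}|,\qquad
\kappa^2=\overline{s|\nabla K|^2+s^2|\nabla^2K|^2}.
\]
Let $H(t)$ be the integral of $|\nabla^2f|^2K$ over the annular region $\{s\le1\}$ at time $t$, plus $\int_{\{s=1\}}|\nabla f|^2$. This region has bounded volume, so $\int H\,dt\to0$ by \eqref{eq: small}.

\begin{Lemma}\label{lem: L2}
We have
\begin{equation}\label{eq: L2}
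\iint_De^2\,\frac{ds\,dt}s\le C,\qquad \iint_D(a^2+\kappa^2)\frac{ds\,dt}s+\int_{-2}^2 a^2(s_0(t),t)\,dt\to0 .
\end{equation}
Moreover, if $K\ge1/4$ on the annulus $\{\sigma\le s\le1\}$ at time $t$, then
\begin{equation}\label{eq: Hardy}
\sigma\,\overline{|\nabla f|^2}(\sigma,t)+\int_{\{\sigma\le s\le1\}}\frac{|\nabla f|^2}s\,dg\le CH(t).
\end{equation}
\end{Lemma}

\begin{proof}
Interior estimates for the Lichnerowicz equation give $a^2\le Cs^{-1}\iint|{\Ric}|^2$, the integral being over the box described above. There $K>1/2$. So the assertions about $a$ follow from \eqref{eq: small}.

Apply the Chern-Gauss-Bonnet formula to the annulus $\{s_0(t)\le s\le1\}$. Its boundary terms are bounded, so $\int|{\Rm}|^2\le C+4\int|{\Ric}|^2$ on this annulus. The mean value inequality for $|{\Rm}|$ then bounds the integral of $e^2/s$ over $\{s\ge Cs_0\}$, away from $s=1$. The remaining layers contribute at most a constant.

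The field $Y=\nabla s/(2s)$ satisfies $\dv Y\ge1/s$ and $|Y|\le2s^{-1/2}$. Integrating $\dv(|\nabla f|^2Y)$ and using the Cauchy-Schwarz inequality gives \eqref{eq: Hardy}. Finally, \eqref{eq: K der} gives $|\nabla^2K|\le C(|\nabla^2f|+s^{-1/2}|\nabla f|)$ over $D$, and the assertion about $\kappa$ follows.
\end{proof}

\subsection{The average of the scalar curvature}

The scalar curvature is the potential in the conjugate heat equation. It could therefore make $K$ small after many scales, and then \eqref{eq: small} would say nothing near the vertex. The next lemma excludes this.

\begin{Lemma}\label{lem: K}
Let $\Phi=(K-1)^2$. Then
\[
\iint_D\overline{|R|}\,ds\,dt\to0\qquad\text{and}\qquad\int_{-2}^2\bar\Phi(s_0(t),t)\,dt\to0 .
\]
\end{Lemma}

\begin{proof}
Let $E=\Ric(\mathbf n,\mathbf n)$, where $\mathbf n=\nabla s/|\nabla s|$. We compute in the charts of Lemma \ref{lem: radial}, where all coefficients are Euclidean up to $O(e)$. The radial Laplacian is $4s\partial_s^2+8\partial_s$. The components of $\mathbf n\otimes\mathbf n-g/4$ are spherical harmonics with eigenvalue $8$. So the Lichnerowicz equation and the identity $2\dv\Ric=\nabla R$ average to
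\begin{align*}
\bar E_t&=4s\bar E_{ss}+8\bar E_s+(2\bar R-8\bar E)/s+O(ea/s^2),\\
0&=2s\bar E_s-s\bar R_s+4\bar E-\bar R+O(ea/s).
\end{align*}
Combining them, we obtain
\[
2\bar R=\partial_t(s\bar E)-\partial_s\big(4s^2\bar E_s+8s\bar E-4s\bar R\big)+O(ea/s).
\]
Integrate over $D$. The boundary terms are bounded by $C\int a(s_0(t),t)\,dt+o(1)$. By \eqref{eq: L2} and the Cauchy-Schwarz inequality, $\iint_D\bar R\to0$. Since $|R|\le R+o(1)$, this proves the first assertion.

Next, $\partial_t\Phi+\Delta\Phi=2|\nabla K|^2+2RK(K-1)$. The errors made in averaging vanish on constants, so they involve only derivatives of $K$. Hence
\[
\bar\Phi_t+\partial_s(4s\bar\Phi_s+4\bar\Phi)=O\big((e\kappa+\kappa^2)/s+\overline{|R|}\big).
\]
The integral of the right-hand side over $D$ tends to zero. Therefore
\[
\int_{-2}^2\big[(4-s_0')\bar\Phi+4s\bar\Phi_s\big](s_0(t),t)\,dt\to0 .
\]
We have $|s_0'|\le1$, and $|s\bar\Phi_s|\le CH^{1/2}$ by \eqref{eq: Hardy}. The second assertion follows.
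\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: bubble}]
Call $t\in[-1,1]$ a \emph{peak} if $s_0(t)\le8s_*(t)$. If $t$ is not a peak, then there is $t'$ with $s_*(t')>4s_*(t)$ and $|t-t'|\le2s_*(t')$. By iteration, every $t\in[-\frac12,\frac12]$ is within $3s_*(t')$ of a peak $t'$. Let $A\gg1/\delta$ be a constant. By Vitali's lemma there are peaks $t_j$, with $s_j=s_*(t_j)$, such that the intervals $I_j=[t_j-As_j,t_j+As_j]$ are disjoint and $\sum s_j\ge1/(10A)$.

\medskip
\noindent\textbf{Claim:} There is a constant $C$ such that, for large $i$ and all $j$,
\[
s_j\le C\int_{I_j}\Big(\int_M|{\Ric}|^2K\,dg+H(t)+\bar\Phi(s_0(t),t)\Big)dt .
\]

By \eqref{eq: small} and Lemma \ref{lem: K}, the Claim gives $\sum s_j\to0$, which is the desired contradiction. To prove it, note that the level set $\{s=s_j\}$ at time $t_j$ contains either a point where $K=1/2$ or a point which is not $\delta/2$-conical.

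In the first case let $|t-t_j|\le cs_j$, with $c$ small. By \eqref{eq: K der}, $K\ge1/4$ on $\{s_j\le s\le1\}$ at time $t$, and $K\le5/8$ somewhere on $\{s=s_j\}$. If $H(t)$ is less than a small constant, then \eqref{eq: K der} and \eqref{eq: Hardy} give $K\le3/4$ on $\{s_j\le s\le9s_j\}$. This annulus contains $\{s=s_0(t)\}$, so $\bar\Phi(s_0(t),t)\ge1/16$. The Claim follows in this case.

In the second case, \eqref{eq: K der} gives $K\ge1/4$ on the box $|s-As_j|,|t-t_j|\le cAs_j$. Suppose that the Claim fails along a sequence. Rescale by $s_j^{-1}$, and take a limit flow based at the final time of this box. Then $\Ric=0$ on the box. Since $R\ge0$ and $\Box R=2|{\Ric}|^2$, the whole limit flow is Ricci-flat, and so it is static. Before rescaling, the base points lie at bounded $d^*$-distance from $\{s=1\}$. So the limit has $\NN\ge-\log|\Gamma|$, by monotonicity.

By our standing assumption the limit is flat. Hence it is $\IR^4/\Gamma'$ with $|\Gamma'|\le|\Gamma|$. It contains an annulus close to an annulus of $\IR^4/\Gamma$. Comparing holonomy, we see that $\Gamma'$ is conjugate to $\Gamma$, and that $s$ is close to the squared distance from the vertex. The convergence is smooth away from the vertex up to time $t_j+cAs_j$. So, for large $i$, all points of $\{s=s_j\}$ at time $t_j$ are $\delta/2$-conical. This is a contradiction.
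\end{proof}

\section{Geometry Near a Cylinder}\label{sec: cyl}

\noindent\textbf{Background assumptions:} In Sections \ref{sec: cyl}--\ref{sec: flux}, $M$ is orientable, the flow is of Type II, and no $\IR^4/\Gamma$ with $\Gamma\ne1$ is a limit soliton. In particular, all limit solitons are smooth.
\medskip

Put $r=R^{-1/2}$ where $R>0$. We denote the entropy of a cylinder $\CC$ by $\mu(\CC)$.

\begin{Definition}
A point $z$ is \emph{$\eps$-close to $\CC$} if the flow rescaled by $R(z)$ is $\eps$-close in $C^{[1/\eps]}$, on the backward parabolic ball of radius $1/\eps$ about $z$, to such a ball in $\CC$. It is \emph{$\eps$-cylindrical} if this holds for some cylinder, and \emph{$\eps$-bad} otherwise.

A sequence $z_i$ is \emph{rooted in $\CC$} at scales $\Lambda_i\to0$ if the blow-up sequence with base points $z_i$ and scales $\Lambda_i$ has the soliton $\CC$ as its $\mathbb F$-limit.
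\end{Definition}

If $z_i$ is rooted at scales $\Lambda_i$ and $d^*(z_i,z_i')\ll\Lambda_i$, then so is $z_i'$. Let $\eps_*$ be the constant of Theorem \ref{thm: rigid}. The aim of this section is the following.

\begin{Proposition}\label{prop: Omega}
There are a cylinder $\CC=(\IS^m/\Gamma)\times\IR^k$, equal to $(\IS^3/\Gamma)\times\IR$ or $\IS^2\times\IR^2$, and a connected Ricci flow spacetime $\Omega$ with boundary, which is a smooth limit of regions in a blow-up sequence, such that:
\begin{enumerate}[(i)]
\item $r\ge r_0>0$ on $\Omega$, $\partial\Omega=\{r=r_0\}$, and the metric $Rg+R^2dt^2$ is complete;
\item every point is $\eps_*$-close to $\CC$, and for each $\eps'>0$ every point with sufficiently large $r$ is $\eps'$-close to $\CC$;
\item time is unbounded from below on $\partial\Omega$;
\item if $q_j\in\Omega$ and $r(q_j)$ is bounded, then the limit flow based at a suitable diagonal sequence of approximating points has tangent flow $\CC$ at infinity.
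\end{enumerate}
\end{Proposition}

Near $\partial\Omega$, closeness refers to the approximating flows. Note that (i) excludes a final time.

\subsection{Existence of bad rooted sequences}

\begin{Lemma}\label{lem: worldline}
Let $\eps$ be small. If $z=(x,t)$ is $\eps$-cylindrical and $t+3r(z)^2<T$, then there is an $\eps$-bad point $z'=(x,t')$ with $t\le t'\le t+3r(z)^2$ and $d^*(z,z')\le Cr(z)$.
\end{Lemma}

\begin{proof}
As long as the worldline is $\eps$-cylindrical, $\partial_tR\ge R^2/2$ along it. This cannot last for time $2r(z)^2$. To bound $d^*$, sum Theorem \ref{thm: Bam}(c) over the intervals on which $R$ doubles.
\end{proof}

\begin{Lemma}\label{lem: near}
Let $p_i,q_i$ be points in a blow-up sequence, with $d^*(p_i,q_i)$ bounded, and suppose that the times of $q_i$ tend to $t'$.
\begin{enumerate}[(a)]
\item Suppose that the flows based at $p_i$ converge smoothly on $(-\infty,t_e)$ to a shrinker $S$ which becomes singular at $t_e$. Then for $t<\min(t',t_e)$ the measures $\nu_{q_i;t}$ converge to a probability measure on $S$. If $t'<t_e$, then $q_i$ converges to a point of $S$.
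\item Suppose that they converge smoothly, on some interval $(-\infty,t_0)$, to a cylinder $\CC$ with extinction time $t_e$. Then $t'\le t_e$. If $t'<t_e$, then $q_i$ converges to a point of $\CC$. If $t'=t_e$, then $q_i$ is rooted in a cylinder of entropy at least $\lim\NN_{q_i}(1)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) At some early time, $\nu_{q_i}$ gives mass at least $1/2$ to a fixed ball. Let $\chi_i$ solve the heat equation, starting from a cutoff function for this ball. Then $\chi_i(q_i)\ge1/2$. The limit of $\chi_i$ is a bounded solution on $S$ with compactly supported initial data, so it tends to zero at spatial infinity. By the maximum principle on $M$, we get $\chi_i\le1/4$ outside a fixed compact region of $S$, up to any given time $t<t_e$. So either $q_i$ lies in this region, or $q_i$ is later than $t$ and $\nu_{q_i;t}$ gives the region mass at least $1/4$. The variance bound finishes the proof.

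(b) By pseudolocality \cite{Per02} and uniqueness \cite{ChZ06}, the convergence extends to all times below $t_e$ at which the flows are defined. So the argument of (a) applies. If $t'>t_e$, then $\int R\,d\nu_{q_i;t}\le2/(t'-t)+o(1)$ fails for $t$ close to $t_e$. If $t'=t_e$, then the limit flow based at $q_i$ is $\CC$, equipped with some conjugate heat flow. A tangent flow at its base point is a limit soliton and a pointed limit of rescalings of $\CC$. So it is a cylinder. The entropy bound follows from monotonicity.
\end{proof}

\begin{Lemma}\label{lem: rooted}
For some $\eps>0$, there is a sequence of $\eps$-bad points which is rooted in a cylinder.
\end{Lemma}

\begin{proof}
Choose $z_i=(x_i,t_i)$ with $(T-t_i)|{\Rm}|(z_i)\to\infty$. We may assume that $\nu_{z_i}$ converges on $M\times(0,T)$. Then $\NN_{z_i}$ converges to a nonincreasing function. Let $\mu_0$ be its limit at $\tau=0$. For each $i$ choose a later term $z_i'$ of the sequence, at a time after $(T+t_i)/2$, with $\NN_{z_i'}((T-t_i)/i)\le\mu_0+1/i$. Put $\lambda_i=d^*(z_i',z_i)$. Then $\lambda_i\to0$ and $\lambda_i^2\ge(T-t_i)/2$. Hence $\NN_{z_i'}(\tau\lambda_i^2)\to\mu_0$ for all $\tau>0$, and the limit based at $z_i'$ at scale $\lambda_i$ is a smooth shrinker $(S,\nu)$.

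The rescaled curvature at $z_i$ tends to infinity. By Lemma \ref{lem: near}(a), the rescaled time of $z_i$ tends to $0$, and $\nu_{z_i}$ converges to a conjugate heat flow $\nu'$ on $S$. By the choice of $\lambda_i$, we have $d_{W_1}(\nu_t,\nu_t')\ge1/2$ for $t\ge-1/4$.

Normalize the potential by $|t|(R+|\nabla f|^2)=f$, and let $p_t$ be a center of $\nu'_t$. By the quadratic growth of $f$ \cite{CZ10}, $f(p_t)\to\infty$ as $t\to0$. A tangent flow of $(S,\nu')$ at time $0$ is a smooth limit soliton, and it is a limit of $(S,|t|^{-1}g_t,p_t)$. As in \cite{BCDMZ21,CMZ23}, the functions $(f-f(p_t))/\sqrt{f(p_t)}$ converge to a function with parallel unit gradient. So this soliton splits off a line. Its entropy is at most $-\eps_0$ by Theorem \ref{thm: Bam}(a), so it is a cylinder.

Thus $z_i$ is rooted in a cylinder, at scales $\Lambda_i\gg|{\Rm}|^{-1/2}(z_i)$. If $z_i$ is not $\eps$-bad, we replace it by the point given by Lemma \ref{lem: worldline}.
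\end{proof}

Among the cylinders in which an $\eps$-bad sequence is rooted, for some $\eps$, fix one of \emph{largest entropy}. Call it $\CC$, and put $\mu=\mu(\CC)$. Fix a corresponding $\eps$, which we may take to be much smaller than $\eps_*$. From now on ``bad'' means $\eps$-bad. For a small constant $\delta>0$, define
\[
\rho(z)=\inf\{a>0:\NN_z(a^2)\le\mu+\delta\}.
\]
If $z_i$ is rooted in $\CC$ at scales $\Lambda_i$, then $0<\rho(z_i)\ll\Lambda_i$. Lemma \ref{lem: near}(b) and the choice of $\CC$ give the following.

\begin{Corollary}\label{cor: exclude}
Suppose that a blow-up sequence based at $p_i$ converges smoothly to $\CC$ on some interval $(-\infty,t_0)$. Then there is no bad sequence $q_i$ with $d^*(p_i,q_i)$ bounded and $\rho(q_i)=1$.
\end{Corollary}

\subsection{Point picking}

\begin{Lemma}\label{lem: pinch}
If $\delta$ is small, the following holds. If $z_i$ is rooted in $\CC$ at scales $\Lambda_i$, and $\rho(z_i)\ll\lambda_i\le\Lambda_i$, then $z_i$ is rooted in $\CC$ at scales $\lambda_i$.
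\end{Lemma}

\begin{proof}
By Theorem \ref{thm: isolated}, a small closed ball $\mathcal U$ about $\CC$ in the $\mathbb F$-topology contains no other limit soliton. By compactness we can choose $\delta$ so that no limit flow in $\partial\mathcal U$ has $\mu\le\NN(\tau)\le\mu+\delta$ for all $\tau$. The rescaled flows depend continuously on the scale. So they stay in $\mathcal U$ at all scales which are at most $\Lambda_i$ and much larger than $\rho(z_i)$.

By monotonicity, there are scales $\lambda_i'$ with $\rho(z_i)\ll\lambda_i'\ll\lambda_i$ at which the limit has constant entropy. That limit is $\CC$. Hence the limit at scales $\lambda_i$ has constant entropy $\mu$, and it is $\CC$ as well.
\end{proof}

\begin{Lemma}\label{lem: pick}
Let $z_i$ be a bad sequence rooted in $\CC$ at scales $\Lambda_i$. After moving $z_i$ by $o(\Lambda_i)$ to another bad sequence, there are $A_i\to\infty$ such that
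\begin{equation}\label{eq: pick}
\rho(q)\le2\rho(z_i)\quad\text{for every bad point $q$ with }d^*(z_i,q)\le A_i\rho(z_i).
\end{equation}
\end{Lemma}

\begin{proof}
Fix $A$. Start from $z_i$. Whenever \eqref{eq: pick} fails with the constant $A$, move to a point which violates it. Each step doubles $\rho$, so each point $q$ that we reach has $d^*(z_i,q)\le A\rho(q)$.

Suppose that the ratios $\rho(q)/\rho(z_i)$ are unbounded as $i\to\infty$. Let $B_i\to\infty$ slowly, and let $q_i$ be the first point for which the ratio exceeds $B_i$. Then $d^*(z_i,q_i)\le2AB_i\rho(z_i)\ll\Lambda_i$, so $\rho(z_i)\ll\rho(q_i)\ll\Lambda_i$. By Lemma \ref{lem: pinch}, the flows based at $z_i$ converge to $\CC$ at scale $\rho(q_i)$. This contradicts Corollary \ref{cor: exclude}. So the process stops after boundedly many steps, within a bounded multiple of $\rho(z_i)$. Now let $A\to\infty$ slowly.
\end{proof}

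\begin{Lemma}\label{lem: no bad}
Let $z_i$ be rooted in $\CC$. Rescale so that $z_i$ is at time $0$, $\rho(z_i)$ is bounded, and $\Lambda_i\to\infty$. Suppose that for some $t_0<0$ there is no bad sequence at bounded $d^*$-distance from $z_i$ with times at most $t_0$. Then the flows, based at centers of $z_i$, converge smoothly to $\CC$ on $(-\infty,t_0)$.
\end{Lemma}

\begin{proof}
By Lemma \ref{lem: worldline}, $R\le3/(t_0-t)$ at bounded $d^*$-distance from $z_i$. So the flows converge to a complete flow, all of whose points are $\eps_*$-cylindrical. By Theorem \ref{thm: rigid}, it is a quotient of a round cylinder. By Lemma \ref{lem: pinch}, its tangent flow at infinity is $\CC$. Hence the quotient is finite and the flow is $\CC$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: Omega}]\

\noindent\textbf{Claim 1:} There is a bad sequence $z_i=(x_i,t_i)$, rooted in $\CC$ at scales $\Lambda_i\ll\sqrt{T-t_i}$, which satisfies \eqref{eq: pick}. Moreover, $\CC\ne(\IS^2\times_{\mathbb Z_2}\IR)\times\IR$.

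\smallskip
Take a sequence as in Lemma \ref{lem: pick}, and rescale so that $\rho(z_i)=1$. By Lemma \ref{lem: no bad} and Corollary \ref{cor: exclude}, there are bad sequences at bounded $d^*$-distance with arbitrarily negative times. They have $\rho\le2$. A diagonal sequence is bad, is rooted in $\CC$, and satisfies $\rho^2\ll T-t$. We decrease $\Lambda_i$ by Lemma \ref{lem: pinch}, and apply Lemma \ref{lem: pick} again.

Suppose that $\CC$ is the twisted cylinder. At scale $\Lambda_i$, take points far from $\mathbb{RP}^2\times\IR$ and close to the extinction time. This gives $\eps$-cylindrical points with $r\ll\Lambda_i$ which are rooted in $\IS^2\times\IR^2$. By Lemma \ref{lem: worldline}, a bad sequence is rooted in $\IS^2\times\IR^2$. Its entropy is $\mu+\log2$, contrary to the choice of $\CC$. This proves Claim 1.

\smallskip
Rescale so that $\rho(z_i)=1$ and $t_i=0$. The time intervals of the flows then exhaust $\IR$. By the convergence of the Nash entropy, there is $\eps_1\in(0,\eps)$ such that $\rho\le Cr$ at the points which are $2\eps_1$-close to $\CC$.

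\medskip
\noindent\textbf{Claim 2:} For each $\eps'>0$ there is $r'$ with the following property. Suppose that $q_i$ is $2\eps_1$-close to $\CC$, that $d^*(z_i,q_i)$ and $r(q_i)$ are bounded, and that $r(q_i)\ge r'$. Then $q_i$ is $\eps'$-close to $\CC$ for large $i$.

\smallskip
If not, take a diagonal sequence of counterexamples, with $r(q_i)\to\infty$ and with $r(q_i)+d^*(z_i,q_i)\ll\min(A_i,\Lambda_i)$. Rescale so that $r(q_i)=1$ and $q_i$ is at time $0$. By \eqref{eq: pick}, a bad sequence at bounded $d^*$-distance has $\rho\to0$. By Lemma \ref{lem: pinch}, the flows near it converge to a copy of $\CC$, whose extinction time is the limiting time of the bad sequence. By Lemma \ref{lem: near}(b), this time is nonnegative. So Lemma \ref{lem: no bad} applies to $q_i$ for every $t_0<0$. The curvature is bounded on a backward parabolic ball about $q_i$, so $q_i$ converges to a point of $\CC$. This contradiction proves Claim 2.

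\smallskip
Choose $r_0$ larger than the number $r'$ for $\eps'=\eps_1/2$. By Lemma \ref{lem: pinch}, a center $p_i$ of $z_i$ at a fixed, very negative time is $\eps_1$-close to $\CC$ and has $r>r_0$. Consider the component containing $p_i$ of the set of points which are $\eps_1$-close to $\CC$ and have $r\ge r_0$. Give it the metric $Rg+R^2dt^2$. At bounded distance from $p_i$ in this metric, both $r$ and $d^*$ are bounded. By Claim 2, the only boundary points there are those with $r=r_0$. Let $\Omega$ be the pointed limit of these components. Then (i) and (ii) hold.

If (iii) failed, the slices of $\Omega$ at very negative times would be complete. As in Lemma \ref{lem: no bad}, they would form a copy of $\CC$, contrary to Corollary \ref{cor: exclude}. Finally, (iv) follows from $\rho\le Cr$ and Lemma \ref{lem: pinch}.
\end{proof}

\section{Construction of the Potential Function}\label{sec: potential}

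We now work on $\Omega$, and we increase $r_0$ whenever it is convenient. We write $F=O_j$ if $|\nabla^lF|\le C_lr^{-j-l}$ for all $l$, and $F=O_\infty$ if this holds for all $j$.

\begin{Proposition}\label{prop: potential}
After rescaling $\Omega$ by a constant, there are solutions $u=u_1,\dots,u_k$ of the heat equation on $\Omega$ with the following properties.
\begin{enumerate}[(a)]
\item $u$ is a smooth limit of solutions $u^i$ on the closed flows. These are defined from times $-\tau_i\to-\infty$ on, and satisfy $|\nabla u^i|\le1$.
\item $h,w,P$ and $R+|\nabla u|^2-1$ are $O_\infty$. If $k=2$, then so are $\nabla^2u_2$, $\langle\nabla u,\nabla u_2\rangle$ and $|\nabla u_2|^2-1$.
\item Let $\varphi=u-t$, and let $\gamma$ be the part of $g$ tangent to the level sets of $(u_1,\dots,u_k)$. Then, as $r\to\infty$,
\[
\varphi=\frac m{2R}+O(\log r),\qquad\nabla^2u=\frac{\gamma}{2\varphi}+O(\varphi^{-3/2}).
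\]
\end{enumerate}
\end{Proposition}

We begin with two consequences of Proposition \ref{prop: Omega}. First, rescalings of $\Omega$ about points with $r\to\infty$ converge to the whole of $\CC$, up to its extinction time. Second, backward worldlines stay in $\Omega$, and $r^2$ grows linearly along them. Two nearby worldlines remain at distance $O(r)$, by the distance distortion estimate \cite[Lemma 8.3]{Per02}. Integrating along worldlines and using connectedness, we find for $a>0$ that
\begin{equation}\label{eq: const}
r|\nabla F|+r^2|\partial_tF|\le Cr^{-a}\quad\Longrightarrow\quad F=\text{const}+O(r^{-a}).
\end{equation}

\subsection{Almost linear solutions of the heat equation}

\begin{Lemma}\label{lem: Liouville}
Let $\xi$ solve the Lichnerowicz equation on $\CC$ for $t<0$. Let $y$ be the coordinate on $\IR^k$. If $|\xi|\le C|t|^{-3/8}(1+|y|^2/|t|)$ for $t\le-1$, then $\xi=\psi\Ric$, where $\psi$ is an affine function of $y$.
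\end{Lemma}

\begin{proof}
Write $\xi=\psi\Ric+\xi'$ with $\xi'\perp\Ric$. The equation preserves this parallel decomposition, and its curvature term is nonpositive on $\xi'$. So $\Box|\xi'|\le0$, and the decay as $t\to-\infty$ gives $\xi'=0$.

Next, $\Box\psi=0$ and $|\psi|\le C|t|^{5/8}(1+|y|^2/|t|)$. A nonzero mode which is nonconstant on the sphere grows backward at least like $|t|^{m/(2m-2)}\ge|t|^{3/4}$. So $\psi$ is an ancient solution of the heat equation on $\IR^k$. Interior estimates as $t\to-\infty$ show that its Hessian vanishes.
\end{proof}

The next two lemmas are proved by weighted blow-up arguments, in the manner of the semi-local maximum principle of Bamler and Kleiner \cite{BK22}.

\begin{Lemma}\label{lem: ua}
There are solutions $u_1,\dots,u_k$ of the heat equation on $\Omega$ with
\[
\nabla^2u_a=O_{5/4},\qquad G_{ab}:=\langle\nabla u_a,\nabla u_b\rangle=\delta_{ab}+O_{1/4}.
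\]
Every combination $\sum c_au_a$ with $|c|=1$ satisfies Proposition \ref{prop: potential}(a).
\end{Lemma}

\begin{proof}
Let $v$ be a limit of solutions of the heat equation on the closed flows, defined for $t\ge-\tau$, with $|\nabla v|\le1$. We claim that
\begin{equation}\label{eq: Hess}
\min(r,\sqrt{t+\tau})\,|\nabla^2v|\le C\Big(r^{-1/4}+\big(r^2/(t+\tau)\big)^{1/8}\Big),
\end{equation}
with $C$ independent of $v$ and $\tau$. The left-hand side is bounded, by interior estimates. Add $\eta>0$ to the bracket, so that the ratio of the two sides has a finite supremum. Suppose that these suprema tend to infinity for some sequence $(v,\tau,\eta)$. At points where half the supremum is attained, $r\to\infty$ and $(t+\tau)/r^2\to\infty$. Rescale there and normalize $\nabla^2v$. The limit is a nonzero solution $\xi$ on $\CC$ with $r|\xi|\le C(r^{-1/4}+r^{1/4})$. By Lemma \ref{lem: Liouville}, $\xi=\psi(y)\Ric$. Letting $r\to0$ gives $\psi=0$, a contradiction. This proves \eqref{eq: Hess}.

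Fix a worldline $p(t)$ in $\Omega$. For large $\tau$, the rescaled flow near $p(-\tau)$ is close to a large piece of $\CC$. Multiply the map $y$ by a logarithmic cutoff function of $|y|$, extend it by zero, and divide by $1+o(1)$. This gives a $1$-Lipschitz map from $M$ to $\IR^k$. Evolve it by the heat equation, which preserves the Lipschitz bound. Let $u^\tau$ be the limit on $\Omega$, and let $G^\tau$ be its Gram matrix.

As $\tau\to\infty$, the rescaled maps converge to a Lipschitz solution on $\CC$ with initial value $y$, that is, to $y$. So $G^\tau(p(-\theta\tau))\to I$ for each $\theta\in(0,\frac12)$. We have $\partial_tG_{ab}=\Delta G_{ab}-2\langle\nabla^2u_a,\nabla^2u_b\rangle$. By \eqref{eq: Hess} and interior estimates, for fixed $t$ and large $\tau$,
\[
\big|G^\tau(p(t))-G^\tau(p(-\theta\tau))\big|\le C\big(r(p(t))^{-1/4}+\theta^{1/8}\big).
\]
Subtract constants from $u^\tau$, let $\tau\to\infty$, and then let $\theta\to0$. The limit has $\nabla^2u_a=O_{5/4}$, and $G\to I$ backward along $p$. Now apply \eqref{eq: const}. A diagonal argument gives the last assertion.
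\end{proof}

\begin{Lemma}\label{lem: b}
There is $b\in\IR^k$ such that $\nabla^2u_a=b_a\Ric+O_\infty$.
\end{Lemma}

\begin{proof}
For $\xi=\nabla^2u_a$, put
\[
\psi=\frac{\langle\xi,\Ric\rangle}{|{\Ric}|^2},\qquad \mathcal E=|\xi-\psi\Ric|+r^{-1}|\nabla\psi|+|\partial_t\psi| .
\]
Then $\mathcal E\le Cr^{-5/4}$, and $\mathcal E$ does not change when a constant multiple of $\Ric$ is added to $\xi$. Fix $N>2$. Suppose that $\sup\mathcal E/(r^{-N}+\eta r^{-5/4})\to\infty$ as $\eta\to0$. At points $z$ where half the supremum is attained, $r\to\infty$. Rescale at $z$, and normalize the solution $\xi-\psi(z)\Ric$ so that $\mathcal E(z)=1$.

Integrating the bounds on $\nabla\psi$ and $\partial_t\psi$ from $z$, we obtain a limit on $\CC$. For $r\ge1$ it satisfies $\mathcal E\le Cr^{-5/4}$ and $|\xi|\le Cr^{-5/4}(1+|y|/r)$. By Lemma \ref{lem: Liouville}, $\mathcal E=c/r$ for a constant $c$. The first bound forces $c=0$, which is a contradiction. Hence $\mathcal E\le C_Nr^{-N}$ for all $N$. Apply \eqref{eq: const} to $\psi$, and then use interior estimates.
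\end{proof}

\subsection{Roundness of the level sets}

The components $\Sigma$ of the level sets of $(u_1,\dots,u_k)$ in a time-slice are almost round copies of $\IS^m/\Gamma$. We call them \emph{fibers}. Keeping the values of the $u_a$ fixed, we can follow a fiber for all earlier times. It moves with normal velocity $-G^{ab}\Delta u_a\nabla u_b=O_2$. The next lemma is in the spirit of Brendle's roundness estimate \cite{Bre13}.

\begin{Lemma}\label{lem: round}
Let $\beta>0$. Suppose that $\partial_t\gamma=-2\Ric_\gamma+O_{2+\beta}$ along these families. Then the trace-free part of $\Ric_\gamma$ is $O_{2+\beta}$, and $\nabla^\Sigma R_\gamma=O_{3+\beta}$.
\end{Lemma}

\begin{proof}
Let $\bar R$ be the average of $R_\gamma$, and put $\theta=m/(2\bar R)$. Then $\theta\approx r^2$, and $d\theta/dt$ is close to $-1$.

Let $m=3$, and let $Z$ be the maximum of the norm of the trace-free Ricci tensor. Its evolution equation gives $Z'\le\frac35Z/\theta+C\theta^{-2-\beta/2}$; the coefficient on the round sphere is $\frac12$. Since $Z\le C/\theta$, integration from $t=-\infty$ gives $Z\le C\theta^{-1-\beta/2}$. The Bianchi identity then controls $\nabla^\Sigma R_\gamma$.

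Let $m=2$, and put $Z=R_\gamma-\bar R$. Then
\[
\frac d{dt}\int Z^2\le-2\int|\nabla Z|^2+4\bar R\int Z^2+C\theta^{-(3+\beta)/2}\|Z\|_{L^2}.
\]
The Kazdan-Warner identity \cite{KW74} says that $\int Z\dv X=0$ for all conformal vector fields $X$. So $Z$ is almost orthogonal to the first spherical harmonics. The next eigenvalue on the round sphere is $3\bar R$, and hence $\int|\nabla Z|^2\ge2\bar R\int Z^2$. Integration from $t=-\infty$ gives $\|Z\|_{L^2}\le C\theta^{-(1+\beta)/2}$.

In both cases, interior estimates give the bounds on the derivatives along the fibers. Since $\nabla^2u_a=b_a\Ric+O_\infty$, transverse derivatives can be exchanged for time derivatives, and obey the same bounds.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: potential}]\

\noindent\textbf{Claim 1:} $b\ne0$.

\smallskip
Otherwise $\nabla^2u_a=O_\infty$. Then the second fundamental form of the fibers, $\Rm(\nabla u_a,\cdot,\cdot,\cdot)$ and $\langle\nabla u_a,\nabla R\rangle$ are all $O_\infty$. So Lemma \ref{lem: round} applies for every $\beta$. It gives $\nabla R=O_\infty$ and $\partial_tR=\frac2mR^2+O_\infty$. By \eqref{eq: const}, $t+m/(2R)$ is bounded on $\Omega$. This contradicts Proposition \ref{prop: Omega}(iii).

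\smallskip
Rotate the $u_a$ and rescale the flow so that $b_1=1$ and, if $k=2$, $b_2=0$. Then $h=O_\infty$. By \eqref{eq: P} and \eqref{eq: const}, $P$ is constant up to $O_\infty$, and the constant is zero by Lemma \ref{lem: ua}. So $w=P-\tr h$ and $R+|\nabla u|^2-1=2\tr h-P$ are $O_\infty$. If $k=2$, then $\nabla^2u_2$ and $\Ric(\nabla u_2)=\dv\nabla^2u_2-\nabla\Delta u_2$ are $O_\infty$, and we apply \eqref{eq: const} to $G_{12}$ and $G_{22}$. This proves (a) and (b).

\medskip
\noindent\textbf{Claim 2:} We have $\Ric=\frac Rm\gamma+O_4$ and
\begin{equation}\label{eq: R}
\partial_tR=\Delta_\Sigma R+\frac2mR^2+\frac{4-2m}{m^2}R^3+O_7 .
\end{equation}

We compute modulo $O_\infty$. Since $(\partial_t+\mathcal L_{\nabla u})g=-2h$, the usual soliton identities hold:
\[
\nabla R=-2\Ric(\nabla u),\qquad\langle\nabla u,\nabla R\rangle=-\partial_tR,\qquad\nabla_{\nabla u}\Ric=O_4 .
\]
By the Ricci identity, $\Rm(X,\nabla u,\nabla u,Y)$ is, up to sign, $(\nabla_X\Ric)(\nabla u,Y)-(\nabla_{\nabla u}\Ric)(X,Y)$. The first term equals $-\frac12\nabla^2R(X,Y)-\Ric^2(X,Y)$, so both terms are $O_4$. The second fundamental form of the fibers is $O_2$. By the Gauss equation, $\Ric|_\Sigma=\Ric_\gamma+O_4$. Thus Lemma \ref{lem: round} applies with $\beta=2$. It gives $\nabla^\Sigma R=O_5$ and the first assertion.

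Now $\nabla R=O_4$, so $\Delta R=O_5$ and $\nabla R=-\frac2mR^2\nabla u+O_5$. Taking the divergence improves this to $\Delta R=O_6$. Hence
\[
\nabla R=-\tfrac2mR^2\nabla u+\nabla^\Sigma R+O_6,\qquad\Ric(\nabla u,\nabla u)=\tfrac1mR^2+O_6 .
\]
It follows that
\[
\Delta R=\Delta_\Sigma R+\big(\tfrac8{m^2}-\tfrac2m\big)R^3+O_7,\qquad|{\Ric}|^2=\tfrac1m\big(R-\tfrac1mR^2\big)^2+O_8 .
\]
Substituting into $\partial_tR=\Delta R+2|{\Ric}|^2$ gives \eqref{eq: R}.

\smallskip
Finally, put $\Psi=\varphi-m/(2R)-\log R$. Since $\partial_t\varphi=R-1+O_\infty$, Claim 2 and its proof give
\[
\partial_t\Psi=\frac{m\,\Delta_\Sigma R}{2R^2}+O_3,\qquad\nabla^\Sigma\Psi=O_1,\qquad\langle\nabla u_a,\nabla\Psi\rangle=O_2 .
\]
Let $\bar\Psi$ be the average of $\Psi$ over the fibers, so that $\Psi-\bar\Psi$ is bounded. The average of $R^{-2}\Delta_\Sigma R$ is $O(r^{-4})$, by integration by parts. The rate of change of the area element is constant on each fiber up to $O(r^{-4})$. Hence $\partial_t\bar\Psi=O(r^{-3})$ and $\nabla\bar\Psi=O(r^{-2})$. By \eqref{eq: const}, $\Psi$ is bounded. Together with Claim 2, this proves (c).
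\end{proof}

\section{Vanishing of the Flux}\label{sec: flux}

By \eqref{eq: P lower} and Proposition \ref{prop: potential}(a), we have $P\ge0$ on $\Omega$. Fix a large $L$, and let $\Omega_L$ be a component of $\{\varphi\ge L\}$. By Proposition \ref{prop: potential} and completeness, the functions $\varphi$, $t$ and, if $k=2$, $u_2$ make $\Omega_L$ a bundle over $[L,\infty)\times\IR^k$. Its fibers have area comparable to $\varphi^{m/2}$. Where $\varphi$ is bounded, so are the geometry and the derivatives of these functions.

\begin{Theorem}\label{thm: flux}
We have $\inf_{\{\varphi=L\}}P=0$.
\end{Theorem}

\begin{proof}
Suppose that the infimum is positive. Put $w_1=w$. If $k=2$, put $w_2=-\Delta u_2-\langle\nabla u,\nabla u_2\rangle$. Then $w_a=O_\infty$ and $\Box w_a=-2\langle h,\nabla^2u_a\rangle$.

\medskip
\noindent\textbf{Claim:} On $\Omega_L$ we have
\begin{equation}\label{eq: sharp}
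|h|+\sum_a|w_a|\le C\varphi^{\frac65-\frac m2}e^{-\varphi},\qquad P\ge c\,\varphi^{-\frac1{10}-\frac m2}e^{-\varphi}.
\end{equation}

We use the following maximum principle. Suppose that $F$ decays faster than every power of $\varphi$, that $F\le0$ on $\{\varphi=L\}$, and that $\Box F\le\frac{11}{10}F/\varphi$ where $F>0$. Then $F\le0$. Indeed, if $\sup\varphi^3F>0$, then $\varphi$ is bounded along a maximizing sequence. For the functions $F$ below we can pass to a local smooth limit, in which the supremum is attained at an interior point. But $\Box\varphi=-1$, so $\Box\varphi^{-3}\ge2\varphi^{-4}$, and this gives a contradiction.

Let $B_p=\varphi^{p-m/2}e^{-\varphi}$. Since $|\nabla\varphi|^2=1-(m+o(1))/(2\varphi)$, we have
\[
\Box B_p=-B_p'-|\nabla\varphi|^2B_p''=(p+o(1))B_p/\varphi .
\]
On $\CC$, the largest eigenvalue of the curvature term in the Lichnerowicz equation is $2R/m$. So $\Box|h|\le\frac{11}{10}|h|/\varphi$ on $\Omega_L$. Also $|\Box w_a|\le C|h|/\varphi$ and $\Box P\ge0$. The Claim follows by applying the maximum principle successively to $|h|-CB_{6/5}$, to $\pm w_a-C'B_{6/5}$, and to $cB_{-1/10}-P$.

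\medskip
We now average in time. For a bounded function $F$, supported where $\varphi$ lies in a compact subset of $(L,\infty)$, put
\[
[F]=\lim_{\Lambda\to\infty}(2\Lambda)^{-k}\int_{-\Lambda}^{\Lambda}\int_{\{|u_2|\le\Lambda\}}F\,dg_t\,dt .
\]
The limit is taken along a fixed ultrafilter, and the condition on $u_2$ is omitted if $k=1$. Boundary terms contribute $O(1/\Lambda)$. Hence $[\dv Y]=0$ and $[\partial_tF-RF]=0$. For $\mathcal D=\partial_t+\nabla u\cdot\nabla$, this gives
\begin{equation}\label{eq: mean}
[\mathcal DF-F\tr h]=0 .
\end{equation}
Note that $\mathcal D\varphi=-w$ and $\nabla\mathcal Du_a=-\nabla w_a$.

Let $\ell\gg L$. Let $\chi=\chi(\varphi)\ge0$ be a cutoff function supported in $[\ell,4\ell]$ and equal to $1$ on $[2\ell,3\ell]$, with $|\chi^{(j)}|\le C\ell^{-j}$. We derive three identities.

First, \eqref{eq: mean} with $F=\chi e^\varphi$ gives
\begin{equation}\label{eq: one}
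[P\chi e^\varphi]=-[w\chi'e^\varphi].
\end{equation}

Second, for $\Box^*=-\partial_t-\Delta+R$, a direct computation gives
\[
\Box^*(\chi e^\varphi)=\big(P\chi+(2w-1)\chi'-|\nabla u|^2\chi''\big)e^\varphi .
\]
We have $[w\,\Box^*(\chi e^\varphi)]=[\chi e^\varphi\,\Box w]$. By \eqref{eq: sharp}, the terms containing $wP$ and $w^2$ are exponentially small in $\ell$, and the term containing $\chi''$ is $O(\ell^{1/5})$. With \eqref{eq: P} and \eqref{eq: one}, we obtain
\begin{equation}\label{eq: two}
[P\chi e^\varphi]=-2\big[\langle h,\nabla^2u\rangle\chi e^\varphi\big]+O(\ell^{1/5}).
\end{equation}

Third, we use that the areas of the fibers are bounded in time. Let $J=\sqrt{\det G}=1+O(1/\varphi)$. Since
\[
\mathcal DG_{ab}=2h(\nabla u_a,\nabla u_b)-\langle\nabla w_a,\nabla u_b\rangle-\langle\nabla u_a,\nabla w_b\rangle,
\]
we have, for $\eta=\eta(\varphi)$,
\[
\mathcal D(J\eta)-J\eta\tr h=-J\eta\langle h,\gamma\rangle-\eta JG^{ab}\langle\nabla w_a,\nabla u_b\rangle-J\eta'w .
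\]
Apply \eqref{eq: mean} and integrate the middle term by parts. The terms containing $\eta'$ cancel, because $G^{ab}\langle\nabla\varphi,\nabla u_b\rangle=\delta^a_1$. So
\[
\big[J\eta\langle h,\gamma\rangle\big]=\big[\eta\,w_a\dv(JG^{ab}\nabla u_b)\big].
\]
The divergence is $O(1/\varphi)$. Taking $\eta=\chi e^\varphi/\varphi$ and using \eqref{eq: sharp}, we get
\begin{equation}\label{eq: three}
\big[J\varphi^{-1}\langle h,\gamma\rangle\chi e^\varphi\big]=O(\ell^{1/5}).
\end{equation}

By Proposition \ref{prop: potential}(c), $2\nabla^2u=J\varphi^{-1}\gamma+O(\varphi^{-3/2})$. So \eqref{eq: sharp}, \eqref{eq: two} and \eqref{eq: three} give
\[
[P\chi e^\varphi]\le C\ell\cdot\ell^{-3/2}\cdot\ell^{6/5}=C\ell^{7/10}.
\]
The lower bound in \eqref{eq: sharp} gives $[P\chi e^\varphi]\ge c\ell^{9/10}$. This is a contradiction for large $\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
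A singularity model of a Type I flow satisfies $|{\Rm}|\le C/|t|$ for $t<0$. On a steady soliton with bounded curvature, $\sup|{\Rm}|$ does not depend on time. So a Type I flow has no steady singularity model.

Let the flow be of Type II, and let $M$ be orientable. If some $\IR^4/\Gamma$ with $\Gamma\ne1$ is a limit soliton, then Theorem \ref{thm: cone} gives (a). Otherwise the background assumptions hold. By Theorem \ref{thm: flux}, there are $q_j\in\{\varphi=L\}$ with $P(q_j)\to0$. Let $\mathcal Y$ be the limit flow based at a diagonal sequence of approximating points. We choose this sequence so that the initial times of the functions $u^i$ tend to $-\infty$ relative to the base points.

By \eqref{eq: P lower}, $\Ric-\nabla^2u^i\to0$ in $L^2(d\nu\,dt)$ on bounded time intervals. The convergence is then locally smooth on the regular part of $\mathcal Y$. Also by \eqref{eq: P lower}, $P\ge-o(1)$ everywhere. Since $P=2\tr h+1-R-|\nabla u^i|^2$, we conclude that $R\le1$ on the regular part of $\mathcal Y$.

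Suppose that $\mathcal Y$ had a singular point, or unbounded curvature, at negative times. By Theorem \ref{thm: Bam}(a) and monotonicity, blowing up at suitable points and scales would give a limit soliton with negative entropy and $R\equiv0$. This is a cone $\IR^4/\Gamma$ with $\Gamma\ne1$, which we have excluded. So $\mathcal Y$ is a complete smooth flow with bounded curvature, and the convergence is smooth.

After subtracting constants, $u^i$ converges to a function $u$ with $\Ric=\nabla^2u$. The scalar curvature is bounded below on a fixed parabolic ball about $q_j$, so $R>0$ on $\mathcal Y$ by the strong maximum principle. The tangent flow at infinity is $\CC$, by Proposition \ref{prop: Omega}(iv). This gives (b).

If $M$ is not orientable, apply the above to its orientation cover. The resulting soliton covers a singularity model of $M$ with at most two sheets. Averaging the potential over the deck group shows that this model is a steady soliton.
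\end{proof}

\appendix
\section{A Rigidity Theorem for Cylinders}\label{app}

\begin{Theorem}\label{thm: rigid}
There is $\eps_*>0$ with the following property. Let $(N^4,g_t)_{t<0}$ be a complete Ricci flow, with bounded curvature on compact time intervals, all of whose points are $\eps_*$-cylindrical. Then its universal cover is a round shrinking $\IS^3\times\IR$ or $\IS^2\times\IR^2$.
\end{Theorem}

We use the following results of Bamler and Lai.

\begin{Theorem}[{\cite[Theorems 1.1 and 1.5--1.7]{BL26}}]\label{thm: BL}
Let $(N^4,g_t)$ be a complete ancient flow with bounded curvature on compact time intervals. Suppose that $(N,\tau^{-1}g_{-\tau},o)\to\IS^2\times\IR^2$ as $\tau\to\infty$, and that the flow is not the round cylinder. Then, in suitable charts about $o$,
\[
\tau^{-1}g_{-\tau}=g_{\rm cyl}+\alpha\big(q_\tau(y)\,g_{\IS^2}+k_\tau\big)+o(\alpha)\quad\text{in }C^\infty_{\rm loc}.
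\]
Here $k_\tau$ is a bounded constant tensor on $\IR^2$, and $q_\tau$ is a polynomial of degree $d$ with bounded coefficients, whose leading part is bounded away from zero. Either $d=1$ and $\alpha=\tau^{-1/2}$, or $d=2$ and $\alpha=1/\log\tau$. In the second case, the rescaled metric agrees on compact sets, up to every power of $\alpha$, with that of a flow with $\Rm\ge0$.
\end{Theorem}

We show that such a flow must pinch too early at a point away from $o$. This step follows the idea of the Liouville theorem of Merle and Zaag \cite{MZ98}.

\begin{proof}[Proof of Theorem \ref{thm: rigid}]
We may assume that $N$ is simply connected. The flow is $\kappa$-noncollapsed. If its points are close to $\IS^3\times\IR$, then $N$ is diffeomorphic to $\IS^3\times\IR$ and is uniformly PIC. By Cho and Li \cite{ChoL23}, a noncompact, noncollapsed, uniformly PIC ancient flow in dimension four is the Bryant soliton or a quotient of the round cylinder. So we may assume that all points are close to $\IS^2\times\IR^2$.

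Then $\partial_tR=(1+O(\eps_*))R^2$, and so $R\le(1+C\eps_*)/|t|$. By \cite{Nab10}, the blow-downs at a fixed point $o$ are shrinkers. They are everywhere close to $\IS^2\times\IR^2$, so they are equal to it by Theorem \ref{thm: isolated}. Suppose that the flow is not the cylinder, so that Theorem \ref{thm: BL} applies. If $d=2$, the mixed sectional curvatures are $-\frac\alpha2\nabla^2q_\tau+o(\alpha)$, and hence $\nabla^2q_\tau\le o(1)$. In both cases, for large $L$ and then large $\tau$, there is a point $x_\tau$ with
\begin{equation}\label{eq: q}
|y(x_\tau)|=L,\qquad q_\tau(y(x_\tau))\le-cL^d .
\end{equation}
Below, the constants $c$ and $C$ do not depend on $L$ or $\tau$.

\medskip
\noindent\textbf{Claim 1:} $\Box\big(|t|^{9/4}|\nabla{\Rm}|\big)\le0$.

\smallskip
Write $\Box\Rm=Q(\Rm)$. The tensors $S_i=\nabla_i\Rm$ satisfy
\[
\Box S_i=DQ(S_i)\pm2\sum_j\Rm(e_i,e_j)\cdot S_j,
\]
where the sign depends on conventions. It suffices to show that on $\IS^2\times\IR^2$ the right-hand side is at most $2R$ as a quadratic form. Let $\mathcal J$ generate the rotations of $T\IS^2$. It commutes with $DQ$. On the subspace where $\mathcal J^2=-j^2$, the second term has norm $jR$.

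In the block decomposition over $\Lambda^+\oplus\Lambda^-$, Hamilton's formula \cite{Ha86} reads
\[
Q(A,B,C)=(A^2+2A^\#+BB^T,\ AB+BC+2B^\#,\ C^2+2C^\#+B^TB).
\]
The cylinder has $A=B=C={\rm diag}(0,0,R/2)$. The eigenvalues of $DQ$ are as follows.
\begin{itemize}
\item On the $(3,3)$ entries, $j=0$ and the eigenvalues are $2R,R,0$.
\item On the other entries of the third rows and columns, $j=1$ and the eigenvalues are $R,0$.
\item On the upper $2\times2$ blocks, $DQ$ is $R$ times the cofactor map. This gives $R$ on conformal blocks, where $j=0$, and $-R$ on anticonformal blocks, where $j=2$.
\end{itemize}
In every case the eigenvalue plus $jR$ is at most $2R$. This proves Claim 1.

\smallskip
Put $Z=|t|^{3/2}|\nabla{\Rm}|$, which is bounded, and $\varrho=d_t(o,\cdot)/\sqrt{|t|}$. By Claim 1,
\begin{equation}\label{eq: Z}
Z(x,t)\le(\tau/|t|)^{3/4}\int Z\,d\nu_{x,t;-\tau}.
\end{equation}
Since the flow is of Type I, $d_{-\tau}\le d_t+C\sqrt\tau$, and $\nu_{x,t;-\tau}$ has Gaussian tails about $x$ at scale $\sqrt\tau$.

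\medskip
\noindent\textbf{Claim 2:} $Z\le C\alpha(1+\varrho)^2$ at time $-\tau$, for large $\tau$.

\smallskip
Let $a(\tau)=\sup Z(1+\varrho)^{-2}$ at time $-\tau$, and let $A$ be a large constant. Where $\varrho\ge\sqrt A$, \eqref{eq: Z} gives $Z(1+\varrho)^{-2}\le CA^{-1/4}a(A\tau)$. Where $\varrho\le\sqrt A$, Theorem \ref{thm: BL} gives $Z\le C_A\alpha$. So $a(\tau)\le C_A\alpha(\tau)+\frac12a(A\tau)$. Since $a$ is bounded and $\alpha$ is decreasing, iteration proves Claim 2.

\smallskip
On any region where $\varrho$ is bounded, Theorem \ref{thm: BL} gives the better bound $Z\le C\alpha(1+\varrho)^{d-1}$ for large $\tau$. Apply \eqref{eq: Z} from time $-2\tau$, using Claim 2 for the tails, and then apply interior estimates. For fixed $L$ and large $\tau$, we obtain
\[
t^2|\nabla^2{\Rm}|(x_\tau,t)\le C\alpha L^{d-1}(\tau/|t|)^{3/4},\qquad-\tau\le t<0 .
\]

Let $\lambda(t)$ be the largest eigenvalue of $\Ric$ at $(x_\tau,t)$, and put $\zeta=1/(2\lambda)-|t|$. By \eqref{eq: q}, $\zeta(-\tau)\le-c\alpha L^d\tau$. The Ricci identity gives $R_{ikjl}\Ric_{kl}=\Ric^2_{ij}+O(|\nabla^2{\Ric}|)$. Hence $\lambda'\ge2\lambda^2-C|\nabla^2{\Ric}|$. As long as $\zeta\le0$, it follows that
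\[
\zeta'\le Ct^2|\nabla^2{\Ric}|\le C\alpha L^{d-1}(\tau/|t|)^{3/4}.
\]
The integral of the right-hand side over $[-\tau,0)$ is at most $C\alpha L^{d-1}\tau$. If $L$ is large, then $\zeta$ stays below a negative constant for all $t<0$. This is impossible, since $\zeta>-|t|$.
\end{proof}

\end{document}
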